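\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbf{P}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\subjclass[2020]{14M10, 14J60, 13C40}

\begin{document}

\title[Jumping lines and Hartshorne's Conjecture]{Jumping lines and Hartshorne's Conjecture for local complete intersections}
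\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Hartshorne's Conjecture predicts that a smooth subvariety of $\bP^n$ of codimension $c<n/3$ is a complete intersection \cite{Har}. We prove a case in which the field is arbitrary, the scheme need not be smooth or even reduced, and only the degrees of the equations are bounded. We give the empty subset of $\bP^n$ codimension $n+1$.

\begin{theorem}\label{thm:main}
There is a function $n_0(c)$ with the following property. Put
\[
N(c,d)=\min\big\{2c^2d,\ \max\{2cd,\,n_0(c)\}\big\}.
\]
Let $X\subseteq\bP^n_\bk$ be an equidimensional subscheme of codimension $c$, cut out by forms of degree at most $d$. If the locus where $X$ is not a local complete intersection has codimension greater than $N(c,d)$ in $\bP^n$, then $X$ is a complete intersection.

In particular, a local complete intersection is a complete intersection when $n\ge 2c^2d$, and also when $n\ge 2cd$ and $n\ge n_0(c)$.
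\end{theorem}

For vector bundles the same method goes much further. The Chern roots of a bundle $E$ of rank $r$ on $\bP^n$ are the complex numbers $\gamma_i$ with $c(E)=\prod_{i=1}^r(1+\gamma_iH)$, where $H$ is the hyperplane class.

\begin{theorem}\label{thm:bundle}
There is a function $K=K(r)$ with the following property. Let $n\ge K$, and let $E$ be a vector bundle of rank $r$ on $\bP^n_\bk$ whose restriction to some subvariety of codimension at most $n/8$ is globally generated. If $E$ is not a direct sum of line bundles, then it has Chern roots $\alpha=\gamma_i$ and $\beta=\gamma_j$, with $i\ne j$, such that
\begin{equation}\label{eq:close}
|\alpha|,|\beta|\ge \frac{n^2}{K}\qquad\text{and}\qquad \Big|\log\frac{\beta}{\alpha}\Big|\le \frac{K\log|\alpha|}{n}.
\end{equation}
\end{theorem}

Thus a globally generated bundle splits if its first Chern class is at most a small multiple of $n^2$. If its Chern roots are well separated, it splits in a range that is exponential in $n$.

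\begin{corollary}\label{cor:zero}
There is a function $K'=K'(c)$ with the following property. Let $n\ge K'$, and let $X\subseteq \bP^n_\bk$ have codimension $c$ and be the zero scheme of a section of a bundle $E$ of rank $c$. Then $E$ splits, and $X$ is a complete intersection, in each of these cases:
\begin{enumerate}
\item $X$ is cut out by forms of degree at most $n^2/K'$;
\item $X$ is smooth and $\deg X\le n^4/K'$;
\item $X$ is smooth, $\deg X\le \exp(n/K')$, and the absolute values of any two nonzero Chern roots of $E(-1)$ differ by a factor of at least $2$.
\end{enumerate}
\end{corollary}

For $n\ge6$, every smooth complex subvariety of codimension two is such a zero scheme, by the Barth--Larsen theorem and Serre's construction. The condition on the roots in (3) then holds whenever $c_1(E)^2\ge\frac92\deg X$.

Most earlier results of this type concern smooth varieties. Hartshorne \cite[Theorem 3.3]{Har} and Barth and Van de Ven \cite{Bar} treated fixed degree and large dimension in characteristic zero. Huneke \cite{Hun} and Erman--Sam--Snowden \cite{ESS} did so in every characteristic, with the codimension of the singular locus in place of the dimension. After an improvement by Park \cite{Par}, Fedorov \cite{Fed} settled the range $\deg X<\dim X$ for smooth $X$ over any algebraically closed field. The closest predecessor of Theorem~\ref{thm:main} is due to Bertram, Ein and Lazarsfeld \cite[Corollary 3]{BEL}, who obtain the range $n\ge2cd$ for smooth complex varieties from a vanishing theorem. As far as we know, Theorem~\ref{thm:main} is new both for smooth varieties in positive characteristic and for nonreduced schemes over $\bC$. In codimension two, the criteria of Ran \cite{Ran} apply when a Chern root is at most linear in $n$, and Holme and Schneider \cite{HS} reach degrees of order $n^2$; see also \cite{BC}. Faltings's criterion \cite{Fal} bounds the number of equations rather than their degrees.

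Both theorems come from restricting a bundle to the lines through a point. Either the splitting type is constant on these lines, or it jumps many times in small codimension. The main new point is that on any large family of lines, the generic splitting type must lie close to the Chern roots. We prove this by comparing the log-concavity of a sequence of intersection numbers with a linear recurrence that it satisfies. A count of lengths on Frobenius thickenings then shows that a local complete intersection with split normal bundle is a complete intersection.

The use of lines of extreme splitting type goes back to the Babylonian tower theorems \cite{BVdV,Sat}, which were extended to local complete intersections in \cite{Fle}. Lemma~\ref{lem:roots} adapts Hartshorne's use of the self-intersection formula in \cite{Har}. Lemma~\ref{lem:turan} is a variant of Tur\'an's power sum method \cite{Tur}, and Lemma~\ref{lem:ruled} is a form of Bogomolov's inequality on a ruled surface. Frobenius thickenings and their filtration by truncated symmetric powers are also used in \cite{Fed}, to estimate spaces of sections for smooth varieties.

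\begin{remark}
We do not prove Hartshorne's Conjecture. Theorem~\ref{thm:main} needs a bound on $d$, and Theorem~\ref{thm:bundle} leaves open the case of two large and nearly equal Chern roots.
\end{remark}

\section{Setup and Background}

Our statements are insensitive to field extension, so we take $\bk$ to be algebraically closed. A subscheme of $\bP^n$ is {\bf equidimensional of codimension $c$} if all of its associated points have codimension $c$. It is a {\bf complete intersection} if, in addition, its saturated ideal has $c$ generators. Varieties are integral, and $\bP(E)$ parametrizes rank one quotients of $E$.

Throughout, $Z\subseteq\bP^n$ is a local complete intersection of pure codimension $c$ and degree $e$, with ideal sheaf $\cI$ and normal bundle $N$. We allow $Z=\bP^n$, with $c=0$. We say that $Z$ is {\bf cut out in degree $d$} if $\cI(d)$ is globally generated. Let $E$ be a bundle of rank $r\ge2$ on $Z$, and assume $n\ge2c+r$. If $\Phi$ is a homogeneous polynomial of degree $j$ in the Chern classes of $E$, we put
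\[
\langle\Phi\rangle=\frac1e\int_Z\Phi\, H^{n-c-j}.
\]
The {\bf Chern roots} of $E$ are the numbers $\gamma_1,\dots,\gamma_r\in\bC$ whose elementary symmetric functions are the $\langle c_j(E)\rangle$.

\begin{lemma}\label{lem:roots}
Let $W\to Z$ be a proper morphism and let $z\in A_k(W)$. If $\Phi$ has degree $j\le k-c$, then
\[
\int \Phi H^{k-j}\cap z=\langle\Phi\rangle\int H^k\cap z.
\]
If $j\le n-2c$, then $\langle\Phi\rangle$ is the value of $\Phi$ at the Chern roots.
\end{lemma}

\begin{proof}
We may assume $W=Z$. In $K^0(Z)$, the class $\sum(-1)^i\Lambda^iN^*$ is the pullback of $[\cO_Z]\in K^0(\bP^n)$. The lowest terms of the Chern characters give $c_c(N)=eH^c$ as operators on rational Chow groups. In $\bP^n$ the class of $z$ is $\delta H^{n-k}$, where $\delta=\int H^k\cap z$. The self-intersection formula \cite[Corollary 6.3]{Ful} therefore gives $eH^c\cap z=\delta H^{n-k}\cap[Z]$. Applying $\Phi H^{k-c-j}$ proves the first claim. Taking $z=\Psi\cap[Z]$ shows that $\langle\Phi\Psi\rangle=\langle\Phi\rangle\langle\Psi\rangle$ in total degree at most $n-2c$, which proves the second.
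\end{proof}

The normal bundle of a nonreduced scheme can be very negative. The next lemma controls this when $n$ is large.

\begin{lemma}\label{lem:bound}
Suppose that $Z$ is cut out in degree $d$, that $c\ge2$, and that $n\ge3c$. Then each Chern root of $N^*(d)$ has absolute value at most $d\,(2d)^{c/(n-3c+1)}$.
\end{lemma}

\begin{proof}
Let $D=\bP(N^*(d))$ be the exceptional divisor of the blowup of $\bP^n$ along $Z$. The class $\xi=dH-D$ is nef and restricts to $\cO(1)$ on $D$. For $1\le k\le n$ we have
\[
0\le D\xi^{k-1}H^{n-k}=d\,\xi^{k-1}H^{n-k+1}-\xi^kH^{n-k}.
\]
By induction $\xi^kH^{n-k}\le d^k$, and so $D\xi^{k-1}H^{n-k}\le d^k$. Let $s_j$ be the complete symmetric function of degree $j$ in the Chern roots, and put $M=n-2c$. For $j\le M$, Lemma~\ref{lem:roots} gives $es_j=D\xi^{c-1+j}H^{n-c-j}$. Hence $0\le s_j\le d^{c+j}$.

Let $\gamma_1$ be a root of largest absolute value, and write $|\gamma_1|=\rho d$. We may assume $\rho\ge1$. Compare coefficients of $t^M$ in the identity
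\[
\frac1{1-\gamma_1t}=\prod_{i\ge2}(1-\gamma_it)\sum_j s_jt^j.
\]
This gives $\rho^M\le d^c(1+\rho)^{c-1}$, and so $\rho^{M-c+1}\le(2d)^c$.
\end{proof}

\begin{lemma}\label{lem:turan}
Let $R\ge2$ and $s\ge1$ be integers, and let $\theta>0$ and $t\ge0$. Let $\theta_1,\dots,\theta_R\in\bC$ have real part at least $\theta$. If $t>0$, assume also that $\theta_1=\theta$ and that $\re\theta_i\ge(1+t)\theta$ for $i\ge2$. Let $u_0=1,u_1,\dots,u_{Rs}$ be nonnegative numbers with $u_{k+1}\le u_1u_k$, which satisfy the linear recurrence with characteristic polynomial $\prod(T-\theta_i)$. Then
\[
u_1\ge\theta\Big(1-\frac{4R^2}{s(1+t)^s}\Big).
\]
\end{lemma}

\begin{proof}
Write $u_1=(1-\eta)\theta$. We may assume $\eta>0$. Put $\epsilon=(1+t)^{-s}$ and $\tau_i=(\theta_i/\theta)^s$. The sequence $w_k=u_{ks}/\theta^{ks}$ is nonincreasing, and $w_k\le\exp(-\eta sk)$. Since $\prod(T-\theta_i)$ divides $\prod(T^s-\theta_i^s)$, the sequence $w$ is killed by $\prod(1-T/\tau_i)$, where $T$ acts by the shift. As $|\tau_i|\ge1$, we get
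\[
1=w_0\le(1+\exp(-\eta s))^R-1.
\]
Hence $\eta s\le\log(2R)\le R$. This proves the lemma when $R\epsilon\ge1/4$.

Suppose $R\epsilon<1/4$. Then $t>0$, so $\tau_1=1$, and $|1/\tau_i|\le\epsilon$ for $i\ge2$. The differences $w_k-w_{k+1}$ lie in $[0,1]$ and are killed by $\prod_{i\ge2}(1-T/\tau_i)$. Therefore
\[
1-\exp(-\eta s)\le w_0-w_1\le(1+\epsilon)^{R-1}-1\le2R\epsilon<\tfrac12,
\]
which gives $\eta s\le4R\epsilon$.
\end{proof}

We will use the following results of Schoenberg \cite{Sch} and of Hironaka and Matsumura \cite[Theorem 3.3]{HM}.

\begin{theorem}\label{thm:schoenberg}
Let $\prod_{i=1}^r(1+\gamma_it)=\sum a_it^i$ be a real polynomial. If all minors of order at most $k$ of the Toeplitz matrix $(a_{j-i})$ are nonnegative, then every nonzero $\gamma_i$ satisfies $|\arg\gamma_i|\le\pi(r-1)/(r+k-1)$.
\end{theorem}

\begin{theorem}\label{thm:G3}
Every formal meromorphic function along a connected subscheme of $\bP^n$ of positive dimension is rational.
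\end{theorem}

Consequently, every formal section of $\cO(a)$ along such a subscheme comes from a form of degree $a$. Indeed, it is a rational section whose polar divisor misses the subscheme and is therefore empty.

We now fix notation for lines. For $x\in Z$, let $F_x\subseteq\bP^{n-1}$ be the set of lines through $x$ that lie in $Z$. The {\bf type} of $\ell\in F_x$ is the vector $v=(v_1\le\dots\le v_r)$ with $E|_\ell\cong\bigoplus\cO(v_i)$. The {\bf flag} of $\ell$ is the fiber at $x$ of the Harder--Narasimhan filtration of $E|_\ell$. In a family of constant type over a reduced base, these filtrations form a filtration by subbundles, so the flag is a morphism to a flag variety. We say that $E$ is {\bf constant} on $B\subseteq F_x$ if all lines in $B$ have the same type and the same flag.

For $a\in\mathbf{R}^r$ we write $a_{\le j}=a_1+\dots+a_j$, and $|a|$ is the Euclidean norm. If $b_{\le r}=b'_{\le r}$, then summation by parts gives
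\begin{equation}\label{eq:abel}
a\cdot(b-b')=\sum_{j<r}(a_{j+1}-a_j)(b'_{\le j}-b_{\le j}).
\end{equation}
If a type $v$ specializes to $v'$, then $v'_{\le j}\le v_{\le j}$ for all $j$, with equality for $j=r$. It follows from \eqref{eq:abel} that $|v'|^2\ge|v|^2+|v'-v|^2$.

For a subvariety $B\subseteq F_x$, let $S_B\to B$ be the family of lines. Let $\sigma$ be the section contracted to $x$, and let $L$ be the hyperplane class of $\bP^{n-1}$. Then $H=L+\sigma$, and both $H$ and $E$ are trivial on $\sigma$. In particular $H^2=HL$.

\begin{lemma}\label{lem:ruled}
Let $C\subseteq F_x$ be an irreducible curve of generic type $v$, and let $S$ be the pullback of $S_C$ to the normalization of $C$. For each $j$ with $v_j<v_{j+1}$, let $Q_j$ be the torsion-free quotient of $E$ on $S$ that restricts to $\bigoplus_{i\le j}\cO(v_i)$ on a general fiber. Write $c_1(Q_j)\cdot H=v_{\le j}\deg C+A_j$. Then
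\begin{equation}\label{eq:ruled}
|v|^2\deg C-2\int_S\ch_2(E)=2\sum_{v_j<v_{j+1}}(v_{j+1}-v_j)A_j+2b,
\end{equation}
where $b$ and the $A_j$ are nonnegative. They all vanish if and only if $E$ is constant on $C$.
\end{lemma}

\begin{proof}
Let $f$ be the class of a fiber of the ruling $\pi$, and let $E_j=\ker(E\to Q_j)$, which is locally free. Since $E|_\sigma$ is trivial, $c_1(E)\equiv v_{\le r}H$. Also $c_1(Q_j)\equiv v_{\le j}H+A_jf$. Hence $E_j|_\sigma$ has degree $-A_j$. It injects into the trivial bundle $E|_\sigma$, so $A_j\ge0$, with equality if and only if it is a constant subbundle.

Each graded piece of the filtration by the $E_j$ has the form $G(wH)$, where $w$ is an entry of $v$ and $G$ is torsion-free and trivial on a general fiber. The sheaf $\pi_*G(-\sigma)$ vanishes and $R^1\pi_*G(-\sigma)$ is torsion. By Riemann--Roch, the length of the latter is $-\ch_2(G)$. This length is zero if and only if $G$ is a vector bundle that is trivial on every fiber. Let $b$ be the sum of these lengths. Adding the Chern characters of the graded pieces and summing by parts gives \eqref{eq:ruled}. Finally, $b=0$ if and only if the type is constant, and in that case the $A_j$ vanish if and only if the flag is constant.
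\end{proof}

\section{Proof of the main results}

Put $\lambda=\langle2\ch_2(E)\rangle=\sum\gamma_i^2$ and $\kappa=\binom r2+c+1$.

\begin{lemma}\label{lem:bogomolov}
Let $B\subseteq F_x$ be a subvariety of dimension $M\ge c+1$ and generic type $v$.
\begin{enumerate}
\item We have $v_{\le r}=\sum\gamma_i$ and $|v|^2\ge\lambda$. Equality holds if and only if $E$ is constant on $B$.
\item If $M\ge\kappa$ and the type is constant on $B$, then $|v|^2=\lambda$.
\item If $M\ge\kappa$ and $|v|^2>\lambda$, then $B$ has a subvariety of codimension at most $\kappa$ whose generic type differs from $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $E$ is trivial on $\sigma$, we may replace $H$ by $L$ when integrating against a Chern class of $E$ of positive degree. Lemma~\ref{lem:roots} then gives $v_{\le r}=\sum\gamma_i$ and
\begin{equation}\label{eq:ch2}
2\int_{S_B}\ch_2(E)L^{M-1}=\lambda\deg B.
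\end{equation}
Let $U\subseteq B$ be the open set of lines of type $v$, and let $C\subseteq B$ be an irreducible curve meeting $U$. Intersecting $B$ with $M-1$ general hypersurfaces of large degree through $C$ gives an effective $1$-cycle that contains $C$, and all of its components meet $U$. Add \eqref{eq:ruled} over this cycle. By \eqref{eq:ch2}, the left side becomes a positive multiple of $|v|^2-\lambda$. So $|v|^2\ge\lambda$, with equality if $E$ is constant on $B$. Conversely, equality forces $E$ to be constant on $C$. Any two points of $B$ lie on an irreducible curve, so (1) follows.

In (2), the flag is a morphism from $B$ to a variety of dimension at most $\binom r2$. Apply (1) to a component of a fiber of dimension at least $c+1$. If (3) failed, then a general linear section of $B$ of dimension $\kappa$ would lie in $U$, contradicting (2).
\end{proof}

We now give two criteria for $E$ to be constant.

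\begin{proposition}\label{prop:linear}
Suppose that $E$ is globally generated. Then $E$ is constant on every subvariety $B\subseteq F_x$ of dimension at least $(r-1)\sum\gamma_i+\kappa$.
\end{proposition}

\begin{proof}
Choose $\ell\in B$ whose type $a$ has the largest norm. The lines of type $a$ form a closed subset of $B$. The versal deformation of $E|_\ell$ has a smooth base of dimension $h^1(\End E|_\ell)$, so this subset has a component of codimension at most
\[
h^1(\End E|_\ell)\le\sum_{i<j}(a_j-a_i)\le(r-1)a_{\le r}.
\]
Here we used $a_i\ge0$. Lemma~\ref{lem:bogomolov}(2) gives $|a|^2=\lambda$. The generic type $v$ of $B$ satisfies $\lambda\le|v|^2\le|a|^2$, and Lemma~\ref{lem:bogomolov}(1) finishes the proof.
\end{proof}

\begin{proposition}\label{prop:quadratic}
There is a constant $K=K(r,c)$ with the following property for $n\ge K$. Suppose that $E$ is globally generated on $Y$, where either $Y=Z$, or $Z=\bP^n$ and $Y$ is a subvariety of codimension at most $n/8$. If $E$ is not constant on some subvariety $B\subseteq F_x$ of dimension at least $n/2-1$, then two of its Chern roots satisfy \eqref{eq:close}.
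\end{proposition}

\begin{proof}
We write $\lesssim$ for inequality up to a positive constant depending only on $r$ and $c$, and we assume that $n$ is large in terms of $r$ and $c$.

\smallskip
{\it Step 1: the roots are nearly real.} A Toeplitz minor of order $k$ in the Chern classes is a skew Schur polynomial. If it is nonzero, its degree is at most $rk$. Such polynomials are numerically nonnegative for globally generated bundles \cite[Example 12.1.7]{Ful}. By Lemma~\ref{lem:roots}, Theorem~\ref{thm:schoenberg} applies with $k=\lfloor n/2r\rfloor$. Hence
\begin{equation}\label{eq:sector}
|\arg\gamma_i|\lesssim1/n
\end{equation}
for every nonzero root. Put $g_i=\re\gamma_i$, and order the roots so that $0\le g_1\le\dots\le g_r$.

Let $s=\lfloor n/2^{r+3}\rfloor$. For $1\le j<r$ with $g_{\le j}>0$, put
\[
t_j=\frac{g_{j+1}-g_j}{g_{\le j}},\qquad \epsilon_j=\frac{4^{r+1}g_{\le j}}{s(1+t_j)^s}.
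\]
For the remaining $j\le r$, put $\epsilon_j=0$. Define $w\in\mathbf{R}^r$ by $w_{\le j}=g_{\le j}-\epsilon_j$.

\smallskip
{\it Step 2: generic types are close to $w$.} Let $B'\subseteq F_x$ be any subvariety of dimension $M\ge3n/8-1$, with generic type $v$. We claim that
\begin{equation}\label{eq:key}
|v-w|^2\le|w|^2-\lambda.
\end{equation}
Let $C$ be a general linear curve section of $B'$, and use the notation of Lemma~\ref{lem:ruled}. Fix $j$ with $v_j<v_{j+1}$, and put $\mu_j=v_{\le j}+A_j/\deg C$. We first show that $\mu_j\ge w_{\le j}$.

Over the lines of type $v$, the rank $j$ Harder--Narasimhan quotient defines a section of $\bP(\Lambda^jE)\to S_{B'}$. Let $W$ be the closure of this section, and let $\xi$ be the class of $\cO(1)$ on $W$. Since $H^M=HL^{M-1}$, we can compute over $C$, which gives
\[
H^{M+1}=\deg C,\qquad \xi H^M=c_1(Q_j)\cdot H=\mu_j\deg C.
\]
We next find a subvariety $W'\subseteq W$ lying over $Y$, of dimension $M'\ge n/4$, such that
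\[
H^{M'}\cdot W'>0,\qquad \xi H^{M'-1}\cdot W'\le\mu_j\,H^{M'}\cdot W'.
\]
If $Y=Z$, take $W'=W$. Otherwise, the refined intersection of $W$ with $Y$ is represented by an effective cycle lying over $Y$, because the tangent bundle of $\bP^n$ is globally generated \cite[\S12.2]{Ful}. Its class on $W$ is a positive multiple of a power of $H$. Since $\xi$ is nef on each of its components, one of them will serve as $W'$.

Put $u_k=(\xi^kH^{M'-k}\cdot W')/(H^{M'}\cdot W')$. Both $\xi$ and $H$ are nef on $W'$. So $u_k\ge0$, and the Khovanskii--Teissier inequalities \cite[\S1.6]{Laz} give $u_{k+1}\le u_1u_k$. Let $R=\binom rj$. On $W'$ we have the relation
\[
\sum_{i=0}^R(-1)^ic_i(\Lambda^jE)\,\xi^{R-i}=0.
\]
By Lemma~\ref{lem:roots}, the numbers $u_0,\dots,u_{M'-c}$ therefore satisfy the recurrence whose characteristic roots are the sums of $j$ of the $\gamma_i$. Note that $M'-c\ge Rs$.

Each of these sums has real part at least $g_{\le j}$. If $g_j<g_{j+1}$, then $\{\gamma_1,\dots,\gamma_j\}$ is stable under conjugation, so its sum is $g_{\le j}$. All the other sums then have real part at least $g_{\le j}+g_{j+1}-g_j$. If $g_{\le j}>0$, then Lemma~\ref{lem:turan} gives $\mu_j\ge u_1\ge w_{\le j}$. If $g_{\le j}=0$, the same inequality is trivial.

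Now \eqref{eq:ruled}, \eqref{eq:ch2} and \eqref{eq:abel} give
\begin{align*}
\lambda&\le|v|^2-2\sum_{v_j<v_{j+1}}(v_{j+1}-v_j)(\mu_j-v_{\le j})\\
&\le|v|^2+2v\cdot(w-v)=|w|^2-|v-w|^2.
\end{align*}
This proves \eqref{eq:key}.

\smallskip
{\it Step 3: the type jumps many times.} Let $v$ be the generic type of $B$. Then $|v|^2>\lambda$ by Lemma~\ref{lem:bogomolov}(1), and this inequality persists under specialization. We can therefore apply Lemma~\ref{lem:bogomolov}(3) a total of $\nu=\lfloor n/8\kappa\rfloor$ times. This produces a subvariety $B'\subseteq B$ of dimension at least $3n/8-1$, with generic type $v'$. Each step lowers some partial sum and raises none. Hence $v_{\le j}-v'_{\le j}\ge\nu/r$ for some $j$, and so $n\lesssim|v-v'|$. Applying \eqref{eq:key} to both $B$ and $B'$ gives $n^2\lesssim|w|^2-\lambda$.

\smallskip
{\it Step 4: conclusion.} By \eqref{eq:abel},
\[
|w|^2-\lambda=\sum_i(\im\gamma_i)^2+2\sum_{j<r}(g_{j+1}-g_j)\epsilon_j+|w-g|^2.
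\]
We have $|w-g|^2\le4\sum\epsilon_j^2$ and $st_j\le2(1+t_j)^{s/2}$. Thus
\[
n^2\lesssim\sum_i(\im\gamma_i)^2+\sum_{j<r,\ g_{\le j}>0}\frac{g_{\le j}^2}{n^2(1+t_j)^{s/2}}.
\]
Consider the largest term on the right. If it is $(\im\gamma_i)^2$, then $n^2\lesssim|\gamma_i|$ by \eqref{eq:sector}, and the pair $\gamma_i,\overline{\gamma_i}$ satisfies \eqref{eq:close}. Otherwise, for some $j$ we have $n^2(1+t_j)^{s/4}\lesssim g_{\le j}\le rg_j$. Then $n^2\lesssim g_j$, and
\[
1\le g_{j+1}/g_j\le1+rt_j\le(1+t_j)^r\le g_j^{4r/s}.
\]
By \eqref{eq:sector}, the pair $\gamma_j,\gamma_{j+1}$ satisfies \eqref{eq:close}.
\end{proof}

To pass from normal bundles to equations we work in characteristic $p>0$. For a power $q$ of $p$, we write $\Fr_q$ for the corresponding power of the absolute Frobenius. We call a bundle {\bf split} if it is a direct sum of bundles of the form $\cO(a)$.

\begin{proposition}\label{prop:frobenius}
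Suppose that $\bk$ has characteristic $p>0$, that $n\ge2c$, and that $\dim Z\ge2$. If $\Fr_q^*(N|_{Z_\red})$ is split for some $q$, then $Z$ is a complete intersection.
\end{proposition}

\begin{proof}
Let $A=\bk[x_0,\dots,x_n]$, and let $Z_q$ be the subscheme defined by $\cI^{[q]}$. Frobenius is flat on $A$. Hence $Z_q$ is a local complete intersection, and it is a complete intersection if and only if $Z$ is. Its normal bundle restricts to $\Fr_q^*(N|_{Z_\red})$ on $Z_\red$. We may therefore assume that $N|_{Z_\red}$ is split.

We claim that if $T$ is a bundle on $Z$ and $T|_{Z_\red}$ is split, then $M=\bigoplus_aH^1(T(a))$ vanishes. This module has finite length, because $Z$ is Cohen--Macaulay of dimension at least two. Regard $T$ as a sheaf on $\bP^n$, and let $T_q$ be its pullback by the Frobenius $\Fr_q$ of $\bP^n$. Flat base change for local cohomology gives
\[
\bigoplus_aH^1(T_q(a))\cong\Fr_q^*M.
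\]
This module has length $q^{n+1}\operatorname{length}(M)$, and it is concentrated in degrees $|a|=O(q)$.

On the other hand, $T_q$ is a vector bundle on $Z_q$. The graded pieces of its $\cI$-adic filtration are the tensor products of $T_q|_Z$ with the truncated symmetric powers of $N^*$. These are bundles on $Z$ of total rank $q^c\operatorname{rank}T$. On $Z_\red$ they split into line bundles $\cO(b)$ with $|b|=O(q)$. Filter further by the powers of the nilradical of $\cO_Z$. We obtain a filtration of $T_q$ with $O(q^c)$ graded pieces of the form $G(b)$, where $G$ belongs to a fixed finite set of coherent sheaves. For any coherent $G$ we have $h^1(G(a))=O(1+|a|)$. Indeed, by local duality these numbers form the Hilbert function of a module $\Ext_A^{n-1}(-,A)$, whose dimension is at most two. Hence $\Fr_q^*M$ has length $O(q^{c+2})$. Since $n+1\ge c+3$, the claim follows.

Now choose $q$ so large that the Frobenius $\Fr_q$ of $Z$ factors through $Z_\red$, and put $\cJ=\cI^{[q]}$. Then
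\[
\cJ/\cI\cJ\cong\Fr_q^*N^*\cong\bigoplus_{i=1}^c\cO_Z(-d_i)
\]
for some integers $d_i$. Since $\cI$ is locally generated by a regular sequence, $\cI^j\cJ/\cI^{j+1}\cJ$ is the degree $q+j$ part of the ideal of $\Sym N^*$ generated by $q$th powers of local sections of $N^*$. It is locally spanned by monomials, so it is a bundle on $Z$ that splits on $Z_\red$. By the claim, the $c$ generators of $\cJ/\cI\cJ$ lift to sections of $\cJ(d_i)$ on the formal completion along $Z$.

The scheme $Z$ is connected because $n\ge2c$. By Theorem~\ref{thm:G3}, these sections are forms, and by Nakayama's lemma they generate $\cJ$ along $Z$. Their zero scheme is thus the disjoint union of $Z_q$ and a scheme $Z'$. Each component of $Z'$ has dimension at least $n-c$ and so would meet $Z$. Hence $Z'$ is empty, and $Z_q$ is a complete intersection.
\end{proof}

\begin{theorem}\label{thm:lci}
There is a function $n_0(c)$ such that, if $Z$ is cut out in degree $d$ and $n\ge N(c,d)$, then $Z$ is a complete intersection.
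\end{theorem}

\begin{proof}
We may assume $c,d\ge2$. The hypotheses and the minimal free resolution of the ideal of $Z$ are preserved by general reduction modulo $p$, so we may assume that $\bk$ has characteristic $p>0$. Put $E=N^*(d)$, which is globally generated, and put $X=Z_\red$. Note that $n\ge2cd$.

\smallskip
{\it Step 1: lines in $Z$.} Let $x,x'\in X$. Choose forms $f_1,\dots,f_c$ of degree $d$ that vanish on $Z$ and generate $\cI$ at both points. A line through $x$ lies in $Z$ if and only if the $f_i$ vanish on it. So $F_x$ is defined in $\bP^{n-1}$ by $cd$ equations, namely the nonconstant coefficients of the polynomials $f_i(x+ty)$ in $t$. Its components have dimension at least $n-1-cd$.

The same equations define the union $C_x\subseteq\bP^n$ of these lines. The equations $f_i(y)=0$ are shared by $C_x$ and $C_{x'}$, so $C_x\cap C_{x'}$ is defined by $2cd-c\le n-1$ equations. A subset of $\bP^k$ defined by fewer than $k$ equations is nonempty and connected. Hence $F_x$ and $C_x\cap C_{x'}$ are nonempty and connected.

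\smallskip
{\it Step 2: $E$ is constant on each $F_x$.} Suppose first that $n\ge2c^2d$. Then $n-3c+1\ge c(4d-3)$, and $(3/2)^{4d-3}\ge2d$. So Lemma~\ref{lem:bound} gives $|\gamma_i|\le3d/2$. Since
\[
n-1-cd\ge\tfrac32c(c-1)d+\tbinom c2+c+1,
\]
Proposition~\ref{prop:linear} applies to every component of $F_x$.

Suppose instead that $n\ge n_0(c)$, with $n_0(c)$ large. Then Lemma~\ref{lem:bound} gives $|\gamma_i|\le2d\le n$, so \eqref{eq:close} is impossible. Since $n-1-cd\ge n/2-1$, Proposition~\ref{prop:quadratic} applies to every component of $F_x$.

In both cases $E$ is constant on each component, and hence on the connected set $F_x$. Since $C_x$ meets $C_{x'}$, all lines in $X$ have the same type.

\smallskip
{\it Step 3: a filtration.} We will use the following fact twice. If $X'$ is reduced and $X'\to X$ is proper and bijective, then it is a finite universal homeomorphism. So $\cO_{X'}^q\subseteq\cO_X$ for large $q$, and the Frobenius $\Fr_q$ of $X$ factors through $X'$.

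Let $F$ be the reduced Fano scheme of lines in $X$, and let $\cU\to F$ be the universal line. The Harder--Narasimhan filtrations define a morphism from $\cU$ to a flag bundle of $E|_X$. By Step 2, its image maps bijectively to $X$. Hence, for some $q$, the bundle $\Fr_q^*(E|_X)$ has a filtration by subbundles which restricts to the Harder--Narasimhan filtration on every line. Its graded pieces have the form $G_i(a_i)$, where $a_1>a_2>\cdots$ and $G_i$ is trivial on every line.

\smallskip
{\it Step 4: the graded pieces.} Let $G$ be a bundle on $X$ that is trivial on every line. Its pullback to $\cU$ comes from $F$, so its fibers at two points of a line are canonically identified, and this identification varies algebraically. Fix $x_0\in X$, and let $P$ be the reduced projective scheme of tuples $(\ell,y,\ell',x)$ with $\ell,\ell'\in F$, $x_0,y\in\ell$ and $y,x\in\ell'$. Transport along $\ell$ and then along $\ell'$ gives a morphism over $X$ from $P$ to the frame bundle $\operatorname{Isom}(G_{x_0},G)$.

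The fiber $P_x$ surjects onto $C_{x_0}\cap C_x$. Each fiber of this map is a product of two sets, each of which is a point, $F_{x_0}$ or $F_x$. So $P_x$ is nonempty, connected and projective, and it maps to a single point of the affine variety $\operatorname{Isom}(G_{x_0},G_x)$. The image of $P$ therefore maps bijectively to $X$, and some Frobenius pullback of $G$ is trivial.

After increasing $q$, we may thus assume that the $G_i$ are trivial. By Serre vanishing, we may also assume that $H^1(X,\cO(a_i-a_j))=0$ for $i<j$. Then $\Fr_q^*(E|_X)$ is split, and Proposition~\ref{prop:frobenius} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
General hyperplane sections of $X$ are equidimensional and cut out in degree $d$. The section of $X$ by a general linear space of dimension $N(c,d)$ is a local complete intersection, so it is a complete intersection by Theorem~\ref{thm:lci}. It therefore suffices to show that if a general hyperplane section $X'=X\cap V(h)$ is a complete intersection of positive dimension, then so is $X$.

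In that case $H^1(\cI_{X'}(a))=0$ for all $a$, so $H^1(\cI_X(a-1))\to H^1(\cI_X(a))$ is surjective. Since $X$ has no zero-dimensional associated points, $H^1(\cI_X(a))=0$ for $a\ll0$, and hence for all $a$. The saturated ideals thus satisfy $I_X/hI_X=I_{X'}$, and $I_X$ has $c$ generators.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bundle}]
We may assume $r\ge2$. Apply Proposition~\ref{prop:quadratic} with $Z=\bP^n$ and $B=F_x=\bP^{n-1}$. If no two roots satisfy \eqref{eq:close}, then $E$ is constant on $B$. The variety $S_B$ is the blowup of $\bP^n$ at $x$, and on it $E$ has a filtration by subbundles with graded pieces $G_i(a_iH)$. Each $G_i$ is pulled back from $B$. It is trivial on $\sigma$ because the flag is constant, so it is trivial. Since $H^1(S_B,\cO(aH))=H^1(\bP^n,\cO(a))=0$ for all $a$, the filtration splits. Pushing forward to $\bP^n$ shows that $E$ splits.
\end{proof}

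\begin{proof}[Proof of Corollary~\ref{cor:zero}]
We may assume $c\ge2$. We have $N=E|_X$, and we apply Theorem~\ref{thm:bundle} with a component of $X$ as the subvariety. In case (1), the bundle $E^*(d)$ is globally generated on $X$ for some $d\le n^2/K'$. By Lemma~\ref{lem:bound}, its Chern roots have absolute value at most $2d$ once $n$ is large. So \eqref{eq:close} fails when $K'$ is large enough.

If $X$ is smooth, then $E(-1)|_X$ is a quotient of $T_{\bP^n}(-1)|_X$ and hence is globally generated. By \eqref{eq:sector}, the Chern roots $\gamma_i$ of $E(-1)$ have nonnegative real part. Therefore
\[
\deg X=\prod_i|1+\gamma_i|\ge\prod_i\max\{1,|\gamma_i|\}.
\]
If $E$ does not split, the first inequality in \eqref{eq:close} gives $\deg X\ge n^4/K^2$. Under the condition on the roots in (3), the second gives $\deg X\ge2^{n/K}$. For large $K'$, these contradict (2) and (3) respectively.
\end{proof}

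\end{document}
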